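\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=3cm]{geometry}

\newtheorem{teo}{Theorem}[section]
\newtheorem{coro}[teo]{Corollary}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lemma}[teo]{Lemma}
\newtheorem*{teoA}{Theorem A}
\newtheorem*{teoB}{Theorem B}
\theoremstyle{definition}
\newtheorem{defin}[teo]{Definition}
\newtheorem{rmk}[teo]{Remark}
\newtheorem{fact}[teo]{Fact}

\newcommand{\R}{\mathcal R}
\newcommand{\M}{\mathcal M}
\newcommand{\A}{\mathcal A}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\xx}{\otimes}
\newcommand{\ddb}{i\partial\bar\partial}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\diag}{Diag}

\title{Hyperbolicity of moduli of curves with a root of large order}
\author{Claude}
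\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the moduli space of curves $C$ of genus $g\geq 2$ with a line bundle $L$ such that $L^{\xx\ell}\cong\omega_C^{\xx k}$. On the components whose level exceeds an explicit function of $g$, we prove the conjectures of Green--Griffiths and Lang and we locate the exceptional set. Every subvariety which is not of general type, and every entire curve not contained in the boundary, lies in the locus where the torsion point attached to $L$ belongs to a proper subgroup of bounded degree of the Jacobian. In particular, every subvariety containing one curve with simple Jacobian is of general type. The same holds for the moduli space of abelian varieties with a single torsion point. As a consequence, a variety carrying a simple abelian variety of maximal variation with large torsion is of general type.
\end{abstract}

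\maketitle

A guiding principle in the birational geometry of the moduli space of curves $\M_g$ is that its finite covers become of general type sooner than $\M_g$ does. The basic examples are the spaces $\R_{g,\ell}^k$ of smooth curves $C$ with an $\ell$th root $L$ of $\omega_C^{\xx k}$. The Prym moduli space is of general type for $g\geq 13$, by a series of works going from \cite{farlud} to \cite{far26}, and the space of curves with a point of order $3$ is of general type for $g\geq 12$ by \cite{cefs}. These results need pluricanonical forms to extend over the singularities of the compactification $\overline\R_{g,\ell}^k$, which Chiodo and Farkas \cite{chiofar} proved for $k=0$, $\ell\leq 6$, $\ell\neq 5$. Galeotti \cite{gal} described the singularities for all $k$ and $\ell$. He showed that a locus of non-canonical singularities, the $J$-locus, is usually present, and that it blocks this approach.

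In this paper we treat roots of large order in every genus. Our aim is to control the Kodaira dimension of all the subvarieties of $\R_{g,\ell}^k$ at once. The conjectures of Green--Griffiths and Lang predict that, in a variety of general type, the subvarieties which are not of general type and the entire curves lie in one proper closed subset. We exhibit such a subset in modular terms.

Write $k/\ell=a/b$ in lowest terms, so that $b$ divides $2g-2$. To a root $L$ we attach the torsion point
$$\eta=L^{\xx b}\xx\omega_C^{\xx -a}\in JC.$$
Its order is constant on each component of $\R_{g,\ell}^k$, and we call it the \emph{level}. For $k=0$ we have $\eta=L$. If no smaller positive power of $L$ is a power of $\omega_C$, the level is $\ell/b\geq \ell/(2g-2)$. We set
$$n_g=(200\cdot 9^g g^4)^2,\qquad \delta_g=g!\,n_g^{\,g}.$$
The \emph{$S$-locus} $S_{g,\ell}^k\subset\R_{g,\ell}^k$ is the closed set where the multiples of $\eta$ all lie on one effective divisor of $JC$ numerically equivalent to $n_g\Theta$.

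\begin{teoA}
For every $g\geq 2$ and all $\ell$ and $k$, the following hold:
\begin{enumerate}[label=\roman{*}., ref=(\roman{*})]
\item every irreducible subvariety of $\R_{g,\ell}^k$ not contained in $S_{g,\ell}^k$ is of general type;
\item the space $\overline\R_{g,\ell}^k$ is Kobayashi hyperbolic modulo the union of $S_{g,\ell}^k$ and the boundary, so every non-constant entire curve lies in this union;
\item at a point of $S_{g,\ell}^k$, the class $\eta$ lies in a proper closed subgroup of $JC$ of degree at most $\delta_g$;
\item on a component of level $r>\delta_g$, no curve with simple Jacobian lies in $S_{g,\ell}^k$, and every $d$-dimensional irreducible subvariety through such a curve has canonical volume at least $\left(r^{1/2g}/128g^3\right)^d$.
\end{enumerate}
The same statements hold, for every $g\geq 1$, for the moduli space $\A_{g,1}(r)$ of principally polarized abelian varieties with a point of order $r$, and for its Satake compactification.
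\end{teoA}

An exceptional locus cannot be avoided: $\R_{g,\ell}^0$ contains unirational subvarieties of dimension $2g-3$ and level $\ell$, for every $\ell$. In Theorem \ref{teo_core} we treat the subvarieties of the $S$-locus too. Each of them is fibered over a variety of general type, and along the fibers a bounded multiple of $\eta$ stays in a constant abelian subvariety of bounded degree. The same analysis removes any hypothesis on the polarization.

\begin{teoB}
For every $g$ there is an effective constant $c(g)$ with the following property. Let $Z$ be a complex variety, and let $A$ be an abelian variety of dimension $g$ over $\C(Z)$ with maximal variation. Suppose that some finite group of rational points of $A$ has image of order larger than $c(g)$ in every non-zero quotient of $A$. Then $Z$ is of general type.
\end{teoB}

When $A$ is simple, the hypothesis only asks for more than $c(g)$ rational torsion points.

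For \emph{full} level structures, statements of this kind are due to Nadel \cite{nadel} for entire curves and to Brunebarbe \cite{brun} for subvarieties; see also Abramovich and V\'arilly-Alvarado \cite{ava} and Cadorel \cite{cad}. They rest on the high ramification of the cover along the whole boundary. This fails for a single torsion point, because some boundary components are unramified at every level. For abelian varieties with real multiplication, the difficulty was overcome by Bakker and Tsimerman \cite{bt}, and Memariansorkhabi \cite{mem} bounded the torsion in terms of the canonical volume of a base of any dimension. For arbitrary abelian varieties, the closest results we know concern bases of dimension one: the bounds on $p$-primary torsion of Cadoret and Tamagawa \cite{ct} (see also \cite{jsx}), and the proof of the geometric torsion conjecture by Looper and Yap \cite{ly}.

Our main tool is the determinant of a basis of theta functions of order $n$ evaluated at multiples of the torsion point. We show that the ratio between its vanishing order and its weight grows with $n$ along the divisors where ordinary cusp forms are of no use: those with small infinite monodromy, and those with non-trivial finite monodromy. It vanishes identically on a subvariety only inside the $S$-locus. Such determinants are the Arakelov--Green functions of Looper \cite{loo}, and the idea of playing torsion points against a short degeneration goes back to Hindry and Silverman \cite{hs}. We use them to modify the Siegel metric, as is done with cusp forms in \cite{nadel, cad}.

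The estimates hold on an arbitrary smooth model, so the $J$-locus needs no separate treatment. We do not decide whether every pluricanonical form extends over it, and we make no attempt to optimize $\delta_g$.

\section{Preliminaries on abelian varieties and their theta functions}

We work over $\C$, except that Section \ref{subs_special} is valid over any algebraically closed field of characteristic $0$. The Kodaira dimension and the canonical volume of a variety are those of a smooth projective model. A point is of general type.

We denote by $(A,h)$ an abelian variety of dimension $g\geq 1$ with an ample class $h$ in its N\'eron--Severi group, and we set $\chi=\chi(A)=h^g/g!$. The degree of a closed subgroup $G$ of dimension $b$ is
$$\deg G=h^b\cdot G=[G:G^0]\cdot b!\,\chi(G^0).$$

\subsection{Special subgroups}\label{subs_special}

\begin{defin}
A finite subgroup $\Gamma\subset A$ is \emph{$n$-special} if it is contained in an effective divisor of class $nh$. It is \emph{special} if it is $n(g,\chi)$-special, where
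$$n(g,\chi)=(200\cdot 9^g g^4\chi)^2.$$
\end{defin}

An $n$-special subgroup is $n'$-special for all $n'\geq n$. In a family the effective divisors of class $nh$ are parametrized by a scheme proper over the base, so being $n$-special is a closed condition. The next lemma is an elementary case of the zero estimates of transcendence theory (see \cite{phil}).

\begin{lemma}\label{lem_zero}
If $\Gamma$ is $n$-special, there is a closed subgroup $G\neq A$, canonically determined by $(A,h,\Gamma,n)$, such that
$$\Gamma\subset G\quad\text{and}\quad\deg G\leq n^{g-\dim G}\, g!\,\chi.$$
\end{lemma}
\begin{proof}
Let $X$ be the intersection of all the effective divisors of class $nh$ containing $\Gamma$. It is invariant under $\Gamma$. Its stabilizer $G=\bigcap_{x\in X}(X-x)$ is a closed subgroup with $\Gamma\subset G\subset X$, and it is an intersection of divisors of class $nh$.

We start from the list consisting of $A$ alone. Whenever a member $V$ of the list is not contained in $G$, we choose a divisor $D$ of class $nh$ containing $G$ but not $V$, and we replace $V$ by the irreducible components of $V\cap D$. The union of the list always contains $G$, and the sum of the numbers $(nh)^{\dim V}\cdot V$ never increases. When the process stops, every component of $G$ is in the list. Thus $n^{\dim G}\deg G\leq n^g h^g$.
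\end{proof}

\begin{coro}\label{cor_m}
If $m^2>2g\chi$, the group $A[m]$ is not $2$-special.
\end{coro}
\begin{proof}
Otherwise we find $G\supset A[m]$ of dimension $b<g$ with
$m^{2(g-b)}\leq [G:G^0]\leq 2^{g-b}\chi\, g!/b!\leq (2g\chi)^{g-b}$.
\end{proof}

\begin{lemma}\label{lem_aut}
If an automorphism $\gamma\neq 1$ of $(A,h)$ fixes $\Gamma$ pointwise, then $\Gamma$ is $4$-special.
\end{lemma}
\begin{proof}
The abelian subvariety $B=(\gamma-1)A$ is non-zero. Take an effective divisor of class $h$ not containing $B$. Being ample it meets $B$, so a translate $D$ by a point of $B$ contains $0$ and not $B$. Let $D'$ be a translate not containing $0$. Then $(\gamma-1)^*D+(\gamma+1)^*D'$ is an effective divisor containing $\Gamma$. Its class is $2\gamma^*h+2h=4h$.
\end{proof}

\subsection{Theta functions}\label{subs_theta}

We refer to \cite{bl} for the general theory. Write $A=V/\Lambda$, and let $H$ be the Hermitian form of $h$ and $E=\im H$. We need coordinates adapted to an arbitrary primitive Lagrangian sublattice $W\subset\Lambda$.

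Choose a basis $w_1,\dots,w_g$ of $W$, and complete it to a basis of $\Lambda$ by vectors $\lambda_i$ such that $E(\lambda_i,w_j)=d_i\delta_{ij}$ with $d_i>0$. The matrix $\mathbf d=\diag(d_i)$ has determinant $\chi$. We identify $V$ with $\C^g$ by the basis $e_j=w_j/d_j$. Let $\beta$ be the skew matrix with entries $\frac12E(\lambda_i,\lambda_j)$. The vectors $\lambda_i-\beta e_i$ span an isotropic subspace. By the Riemann relations they are the columns of a matrix $\tau$ in the Siegel space $\HH_g$, and
$$\Lambda=(\tau+\beta)\Z^g+\mathbf d\Z^g,\qquad H(z,z')=z^tY^{-1}\bar z',\qquad Y=\im\tau.$$
We write the points of $V$ as $\tau u+v$ with $u,v\in\RR^g$. We use the notation $M[x]=x^tMx$.

For $n$ even, let $\mathcal L_n$ be the line bundle with Appell--Humbert data $(nH,1)$. It carries a Hermitian metric with translation invariant curvature, unique up to a scalar, and it has $N=\chi n^g$ independent sections. After multiplication by $\exp(-\frac\pi2 nY^{-1}[z])$, its sections are the entire functions such that
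$$f(z+(\tau+\beta)p+\mathbf dp')=e^{-\pi in\tau[p]-2\pi in\,p\cdot z}f(z),\qquad p,p'\in\Z^g,$$
and the metric is $|f(z)|^2\exp(-2\pi nY^{-1}[\im z])$. Let $I_n$ be a set of representatives of $(n\mathbf d)^{-1}\Z^g/\Z^g$. As $n\beta$ is integral, the functions
$$\theta_a(z)=\sum_{p\in\Z^g}e^{2\pi in\,a^t\beta p}\,e^{\pi in\tau[a+p]+2\pi in(a+p)\cdot z},\qquad a\in I_n,$$
are sections. At the point $x=\tau u+v$, their values in a unitary frame are
\begin{equation}\label{eq_theta}
\vartheta_a(\tau;x)=e^{\pi in\tau[u]}\theta_a(\tau u+v)=\sum_{p\in\Z^g}e^{2\pi in(a^t\beta p+(a+p)\cdot v)}\,e^{\pi in\tau[a+p+u]}.
\end{equation}
In particular
\begin{equation}\label{eq_abs}
|\vartheta_a(\tau;x)|\leq\sum_{p\in\Z^g}e^{-\pi nY[a+p+u]}.
\end{equation}
We integrate for the Haar probability measure, first in $v$ and then in $u$. This shows that the $\theta_a$ form an orthogonal basis, with squared norms equal to $\det(2nY)^{-1/2}$.

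\subsection{Families and the Siegel metric}

A \emph{marked family} over a connected reduced complex space $U$ is a holomorphic family of polarized abelian varieties together with a finite group $\Gamma$ of sections. This group injects in every fiber. Locally on $U$, the matrix $\tau$ is holomorphic, while $\mathbf d$, $\beta$ and the coordinates $(u,v)$ of a torsion section are constant. The family has \emph{maximal variation} if $d\tau$, that is the Kodaira--Spencer map, is generically injective. This does not depend on the polarization.

The invariant K\"ahler form $\sigma=-\ddb\log\det Y$ of $\HH_g$ pulls back to a well defined form $\sigma=i\sum\sigma_{\mu\bar\nu}\,dz_\mu\wedge d\bar z_\nu$ on any smooth base. At $\tau=iI$, the metric and its bisectional curvature are given on symmetric matrices by
$$|\xi|^2=\tfrac14\tr(\xi\bar\xi),\qquad R(\xi,\bar\xi,\zeta,\bar\zeta)=-\tfrac18\tr(\xi\bar\xi\zeta\bar\zeta)\leq 0.$$
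By the Cauchy--Schwarz inequality, $R(\xi,\bar\xi,\xi,\bar\xi)\leq-\frac2g|\xi|^4$. Bisectional curvature decreases on submanifolds, and the Ricci curvature in a direction $\xi$ is a sum of bisectional curvatures over an orthonormal basis containing $\xi$. Therefore, where $d\tau$ is injective,
\begin{equation}\label{eq_ricci}
\ddb\log\det(\sigma_{\mu\bar\nu})\geq\frac2g\,\sigma.
\end{equation}

\section{The theta determinant of a finite subgroup}

\begin{defin}
Consider a finite subgroup $\Gamma\subset A$, an even integer $n$ and an orthonormal basis $s_1,\dots,s_N$ of $H^0(A,\mathcal L_n)$. We set
$$\psi_n(A,\Gamma)=\frac2N\log\det\Big(\sum_{x\in\Gamma}\langle s_i(x),s_j(x)\rangle\Big)_{i,j}\in\RR\cup\{-\infty\}.$$
\end{defin}

This number depends only on $(A,h,\Gamma)$ and $n$. It is finite if and only if no non-zero section of $\mathcal L_n$ vanishes on $\Gamma$. In particular it is finite when $\Gamma$ is not $n$-special. By the Cauchy--Binet formula,
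\begin{equation}\label{eq_cb}
\psi_n(A,\Gamma)=\log\det(2nY)+\frac2N\log\sum_{\mathbf x}|F_{\mathbf x}(\tau)|^2,\qquad F_{\mathbf x}(\tau)=\det\big(\vartheta_a(\tau;x)\big)_{a\in I_n,\,x\in\mathbf x},
\end{equation}
where $\mathbf x$ runs over the subsets of $\Gamma$ with $N$ elements. We keep the coordinates $(u,v)$ of the points fixed, so that each $F_{\mathbf x}$ is holomorphic on $\HH_g$. Thus, in a family where $\Gamma$ is locally given by sections, $e^{\psi_n}$ is continuous and the set $\{\psi_n=-\infty\}$ is analytic. Outside this set $\psi_n$ is smooth and
\begin{equation}\label{eq_psh}
\ddb\psi_n\geq-\sigma.
\end{equation}
The right hand side does not depend on $n$. We now show that the singularities of $\psi_n$ grow with $n$.

\subsection{Vanishing at a special fiber}

\begin{lemma}\label{lem_heat}
Suppose that $\Gamma$ is $4$-special for the period matrix $\tau_*$, and set $j=\lfloor n/8g\rfloor$. Then every $F_{\mathbf x}$ vanishes at $\tau_*$ to order at least $Nj/4$.
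\end{lemma}
\begin{proof}
Let $D\supset\Gamma$ be a divisor of class $4h$. The space $H^0(\mathcal L_n(-jD))$ has dimension
$$\chi(n-4j)^g\geq N\left(1-\tfrac1{2g}\right)^g\geq N/2.$$
Consider an element $\sum c_a\theta_a$ of this space and a point $x\in\Gamma$ with coordinates $(u,v)$. Keeping the $c_a$ fixed, we set
$$f(\tau,\zeta)=e^{\pi in\tau[u]+2\pi in\,u\cdot\zeta}\sum_ac_a\theta_a(\tau u+v+\zeta).$$
This is a series with constant coefficients in the exponentials $e^{\pi in\tau[y]+2\pi in\,y\cdot\zeta}$, with $y=a+p+u$. So it satisfies the heat equation: each derivative of order $\nu$ in $\tau$ is a constant multiple of a derivative of order $2\nu$ in $\zeta$. As $f(\tau_*,\zeta)$ vanishes to order at least $j$ at $\zeta=0$, the function $f(\tau,0)=\sum c_a\vartheta_a(\tau;x)$ vanishes to order at least $j/2$ at $\tau_*$.

After a constant change of basis, at least $N/2$ rows of the matrix defining $F_{\mathbf x}$ therefore vanish to order at least $j/2$.
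\end{proof}

\subsection{Vanishing along a degeneration}

Consider a marked family over $\Delta^*\times\Delta^{d-1}$, with coordinates $(t,z)$, and let $T$ be its monodromy on $\Lambda$. The estimates below are meant in a neighborhood of the origin.

\begin{lemma}\label{lem_normal}
There is an integer $1\leq e\leq 9^g$, equal to $1$ if $T=1$, with the following property. After the base change $t=s^e$, and for a suitable $W$ fixed pointwise by $T^e$,
$$\tau=\frac{\log s}{2\pi i}\,Q+\tau_0(s,z),$$
where $Q$ is an integral positive semidefinite symmetric matrix and $\tau_0$ is holomorphic on $\Delta^d$. Moreover, for some $\varepsilon>0$,
\begin{equation}\label{eq_Y}
Y\geq\varepsilon I-\frac{\log|2s|}{2\pi}\,Q.
\end{equation}
\end{lemma}
\begin{proof}
By the monodromy theorem in weight one \cite[Theorem 6.1]{schmid}, the eigenvalues of $T$ are roots of unity and its Jordan blocks have size at most $2$. Let $e$ be the order of $T$ modulo $3$. The ring $\mathbb F_3[T]$ has at most $9^g$ elements, so $e\leq 9^g$. A root of unity congruent to $1$ modulo $3$ equals $1$, hence $(T^e-1)^2=0$.

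The image of $T^e-1$ is isotropic and its orthogonal is the kernel. Let $W$ be a primitive Lagrangian sublattice containing the image. Then $W$ is fixed, and the monodromy replaces $\tau$ by $\tau+Q$, with $Q$ integral and symmetric. For $p\in\Z^g$, the function $e^{2\pi i\tau[p]}$ is single valued, bounded and nowhere zero. It is thus $s^{Q[p]}$ times a unit of $\Delta^d$. This shows that $Q\geq0$ and that $\tau_0$ extends.

Finally, the matrix $Y+\frac{\log|2s|}{2\pi}Q$ is harmonic in $s\in\Delta$ and positive definite for $|s|=1/2$. The minimum principle gives \eqref{eq_Y}.
\end{proof}

\begin{lemma}\label{lem_trop}
In the situation of Lemma \ref{lem_normal}, let $\Gamma'$ be either $\Gamma$ or a group $A[m]$, and let $n$ be even. Then
$$\psi_n(A,\Gamma')\leq O(\log\log|s|^{-1}).$$
Suppose moreover that $\xi\in\RR^g$ is such that $w=Q\xi$ lies in $\Z^g\setminus n\Z^g$, and that $w\cdot u\in\Z$ for every point $\tau u+v$ of $\Gamma'$. Then
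$$\psi_n(A,\Gamma')\leq\frac n{20\,Q[\xi]}\log|s|^2+O(\log\log|s|^{-1}).$$
\end{lemma}
\begin{proof}
By \eqref{eq_abs} and \eqref{eq_Y} the $\vartheta_a$ are bounded, and $\log\det Y\leq O(\log\log|s|^{-1})$. This gives the first claim.

Denote by $\|\cdot\|$ the distance to the nearest integer. For a point of $\Gamma'$ and $p\in\Z^g$, the Cauchy--Schwarz inequality for $Q$ gives
$$Q[a+p+u]\geq\frac{(w\cdot(a+p+u))^2}{Q[\xi]}\geq\frac{\|w\cdot a\|^2}{Q[\xi]}.$$
Using \eqref{eq_abs} and \eqref{eq_Y} again, we get
$$|\vartheta_a(\tau;x)|^2=O\big(|s|^{n\|w\cdot a\|^2/Q[\xi]}\big)\qquad\text{for all }x\in\Gamma'.$$
As $w\notin n\Z^g$, the character $a\mapsto e^{2\pi i\,w\cdot a}$ of $(n\mathbf d)^{-1}\Z^g/\Z^g$ is non-trivial. Hence
$$\sum_{a\in I_n}\|w\cdot a\|^2\geq\sum_{a\in I_n}\frac{1-\cos(2\pi\,w\cdot a)}{2\pi^2}=\frac N{2\pi^2}>\frac N{20}.$$
Thus $|F_{\mathbf x}|^2=O(|s|^{nN/(20Q[\xi])})$, and we conclude by \eqref{eq_cb}.
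\end{proof}

We combine two theta determinants. Let $m$ be the least odd positive integer with $m^2>2g\chi$. We have $m^2\leq9g\chi$.

\begin{defin}
The \emph{potential} of $(A,h,\Gamma)$ is
$$\psi=\psi_2(A,A[m])+\psi_{n(g,\chi)}(A,\Gamma).$$
\end{defin}

By Corollary \ref{cor_m} it is finite whenever $\Gamma$ is not special. By \eqref{eq_psh} it satisfies $\ddb\psi\geq-2\sigma$.

\begin{prop}\label{prop_key}
For every marked family over $\Delta^*\times\Delta^{d-1}$ with monodromy $T\neq1$,
$$\psi\leq\frac{11g}5\log|t|^2+O(1).$$
\end{prop}
\begin{proof}
We write $n=n(g,\chi)$ and we apply Lemma \ref{lem_normal}.

\emph{Step 1.} Suppose $Q=0$. By \eqref{eq_Y} the family extends over $s=0$. The complex structures on $\Lambda\xx\RR$ at $(s,z)$ and at $(e^{2\pi i/e}s,z)$ are conjugate under $T$. Therefore $T$ is a non-trivial automorphism of each polarized fiber over $s=0$. It fixes $\Gamma$ pointwise, because $\Gamma$ consists of sections of the original family.

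By Lemmata \ref{lem_aut} and \ref{lem_heat}, the holomorphic functions $F_{\mathbf x}(\tau(s,z))$ vanish along $s=0$ to order at least $Nj/4$, with $j=n/8g$. Since $\psi_2(A,A[m])$ is bounded, we get $\psi\leq\frac j{2e}\log|t|^2+O(1)$, and $j/2e>3g$.

\emph{Step 2.} Suppose $Q\neq0$, and let $q$ be the least positive value of $Q$ on $\Z^g$. We first assume $q<\sqrt n$. Take $\xi\in\Z^g$ with $Q[\xi]=q$. The vector $w=Q\xi$ is not in $n\Z^g$, as $0<w\cdot\xi<n$.

A section $\tau u+v$ of $\Gamma$ is single valued. Hence $Qu\in\Lambda\cap\RR^g\subset\Z^g$, and $w\cdot u=\xi\cdot Qu$ is an integer. So Lemma \ref{lem_trop} applies to $\psi_n(A,\Gamma)$, with coefficient
$$\frac n{20q}\geq\frac{\sqrt n}{20}\geq10\cdot9^g g.$$

\emph{Step 3.} We now assume $q\geq\sqrt n$. The form $Q$ is positive definite on the lattice $\Z^g/(\Z^g\cap\ker Q)$. The dual lattice is $\Z^g\cap Q\RR^g$, with the form $Q\xi\mapsto Q[\xi]$. By Minkowski's theorem the product of the minima of these two forms is at most $g^2$. So there is a primitive vector $w=Q\xi\in\Z^g$ with $Q[\xi]\leq g^2/q$.

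As $m$ is odd, $mw\notin2\Z^g$. Moreover $mw\cdot u\in\Z$ for every point of $A[m]$. So Lemma \ref{lem_trop} applies to $\psi_2(A,A[m])$ and to the vector $m\xi$, with coefficient
$$\frac2{20\,m^2Q[\xi]}\geq\frac{\sqrt n}{90\,g^3\chi}=\frac{20}9\cdot9^g g.$$

In Steps 2 and 3 the other summand of $\psi$ is at most $O(\log\log|s|^{-1})$. As $e\leq9^g$ and $20/9>11/5$, the proposition follows.
\end{proof}

We will also need a global bound.

\begin{lemma}\label{lem_bounded}
For principal polarizations, $\psi$ is bounded from above in terms of $g$ and of the order of $\Gamma$.
\end{lemma}
\begin{proof}
We may take $\beta=0$, $\mathbf d=I$ and $\tau$ Siegel reduced (see \cite[Chap.~V]{igusa}). Then the diagonal entries of $Y$ satisfy $\sqrt3/2\leq y_1\leq\dots\leq y_g$, we have $\det Y\leq y_g^g$, and $Y\geq c\diag(y_i)$ for a constant $c>0$ depending on $g$. By \eqref{eq_abs},
$$|\vartheta_a(\tau;x)|=O\big(e^{-\pi nc\,y_g\|a_g+u_g\|^2}\big).$$
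So all the entries of both determinants are bounded. For $\psi_2(A,A[m])$, in a row with $a_g=1/2$ we have $\|a_g+u_g\|\geq1/2m$. Therefore $\psi\leq2g\log y_g-c'y_g+O(1)$, with $c'>0$.
\end{proof}

\section{The base of a family with large torsion}

\subsection{A metric on the canonical bundle}

\begin{prop}\label{prop_metric}
Let $Z$ be a connected complex manifold and $U$ the complement of a proper closed analytic subset. Consider a marked family over $U$ with maximal variation, such that $\Gamma$ is not special in some fiber. Then the local functions
$$\varphi=\log\det(\sigma_{\mu\bar\nu})+\frac\psi{2g}$$
extend to plurisubharmonic weights of a singular metric on $K_Z$. On the dense open subset of $U$ where they are finite, they are smooth and $\ddb\varphi\geq\sigma/g$.
\end{prop}
\begin{proof}
The functions $e^\varphi$ are the local densities of a volume form, so they define a metric on $K_U$. The inequality follows from \eqref{eq_ricci} and $\ddb\psi\geq-2\sigma$. As $e^\varphi$ is continuous, $\varphi$ is plurisubharmonic on $U$.

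A plurisubharmonic function extends across an analytic subset if it is locally bounded from above, and it always extends in codimension at least $2$. So it suffices to bound $\varphi$ from above on a chart where $U=\Delta^*\times\Delta^{d-1}$.

If $T=1$, the family extends by Lemma \ref{lem_normal}, and $e^\varphi$ is continuous. Suppose $T\neq1$. By the same lemma, $Y^{-1}$ and $\partial\tau/\partial z$ are bounded, and $\partial\tau/\partial t=O(|t|^{-1})$. Hence $\det(\sigma_{\mu\bar\nu})=O(|t|^{-2})$, and Proposition \ref{prop_key} gives
\begin{equation}\label{eq_slack}
\varphi\leq\tfrac1{10}\log|t|^2+O(1).\qedhere
\end{equation}
\end{proof}

\begin{fact}[{\cite[Theorem 1.2]{bou}}]\label{fact_vol}
Suppose that a line bundle on a projective manifold of dimension $d$ has a metric with plurisubharmonic weights $\varphi$, smooth on an open set $\Omega$. Then its volume is at least $\int_\Omega(\frac1{2\pi}\ddb\varphi)^d$.
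\end{fact}

\begin{teo}\label{teo_gt}
Consider an algebraic marked family with maximal variation over an irreducible variety $U$. If $\Gamma$ is not special in some fiber, then $U$ is of general type.
\end{teo}
\begin{proof}
Being special is a closed condition, so we may shrink $U$ and assume that it is open in a smooth projective variety $Z$ of dimension $d$. By Proposition \ref{prop_metric} and Fact \ref{fact_vol},
$$\vol(K_Z)\geq\int_U\Big(\frac\sigma{2\pi g}\Big)^d>0.\qedhere$$
\end{proof}

\subsection{The canonical volume}

To estimate the volume we create a pole at one point. We do so by comparing the family with one of its own fibers.

\begin{teo}\label{teo_vol}
Consider an algebraic marked family, principally polarized and with maximal variation, over an irreducible variety $U$ of dimension $d$. Suppose that some fiber is simple and that $\Gamma$ has order $r>\delta_g$. Then the canonical volume of $U$ is at least $(r^{1/2g}/128g^3)^d$.
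\end{teo}
\begin{proof}
The non-simple fibers lie over a countable union of closed subvarieties. So we may again assume that $U$ is open in a smooth projective variety $Z$, and we may choose a point $o\in U$ where $d\tau$ is injective and the fiber $A_o$ is simple. By Lemma \ref{lem_zero}, a special subgroup of $A_o$ has at most $\delta_g$ elements. Thus $\Gamma$ is not special in $A_o$, and the weight $\varphi$ of Proposition \ref{prop_metric} is smooth near $o$.

Set $j=\lfloor r^{1/2g}/32g^2\rfloor$. Since $r>\delta_g$ we have $j\geq1$, hence $j\geq r^{1/2g}/64g^2$. Consider the family $A\times A_o$ with the product polarization, marked by $\Gamma'=\{(x,x(o)):x\in\Gamma\}$. Its Siegel form is still $\sigma$. We define
$$\psi'=\psi_{16gj}(A\times A_o,\Gamma').$$
Over $o$, the exchange of the two factors fixes $\Gamma'$. By Lemma \ref{lem_aut}, and by Lemma \ref{lem_heat} in dimension $2g$, in coordinates $z$ centered at $o$ we have
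$$\psi'\leq\tfrac j2\log|z|^2+O(1).$$

We claim that $o$ is isolated in the analytic set $\{\psi'=-\infty\}$. Otherwise this set contains a germ of curve through $o$. At a very general point $z$ of this germ, $A_z$ is simple and not isogenous to $A_o$. The proper abelian subvarieties of $A_z\times A_o$ are then $0$ and the two factors, and they meet $\Gamma'$ trivially. So a proper closed subgroup containing $\Gamma'$ has at least $r$ components. But Lemma \ref{lem_zero} provides one of degree at most $(2g)!\,(16gj)^{2g}<r$. This proves the claim.

The weights $\varphi'=\varphi+\psi'/g$ are plurisubharmonic on $U$ by \eqref{eq_psh}. They extend to $Z$ as in Proposition \ref{prop_metric}. Indeed, along a divisor with $T=1$ the function $\psi'$ is bounded from above, and along the other divisors we combine \eqref{eq_slack} with the first estimate of Lemma \ref{lem_trop}.

Fix $0<\gamma<j/2g$, and a small ball around $o$ on whose closure $\varphi'$ is smooth except at $o$. For $0<\varepsilon<1$, we replace $\varphi'$ on this ball by
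$$\max\big(\varphi',\ \gamma\log(|z|^2+\varepsilon)-M\big).$$
For a large constant $M$ this equals $\varphi'$ near the boundary of the ball, so we obtain a new metric on $K_Z$ with plurisubharmonic weights. The maximum equals its second entry on a smaller ball, independent of $\varepsilon$. The Monge--Amp\`ere mass of this smaller ball tends to $\gamma^d$ as $\varepsilon\to0$. By Fact \ref{fact_vol}, $\vol(K_Z)\geq(j/2g)^d$.
\end{proof}

\subsection{The Kobayashi pseudodistance}

A complex space is \emph{hyperbolic modulo} a closed subset if the Kobayashi pseudodistance of two distinct points is positive whenever one of them is outside the subset.

\begin{teo}\label{teo_kob}
Let $X$ be a Zariski open subset of an irreducible variety $\overline X$. Suppose that $X$ carries a principally polarized algebraic marked family, with quasi-finite moduli map, such that $\Gamma$ is special in no fiber. Then $\overline X$ is hyperbolic modulo $\overline X\setminus X$.
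\end{teo}
\begin{proof}
Consider a non-constant holomorphic map $f\colon\Delta\to\overline X$ whose image meets $X$. We obtain a marked family with maximal variation on the complement of a discrete subset of $\Delta$. We write
$$f^*\big(e^{\psi/2g}\sigma\big)=e^\varphi\,i\,dt\wedge d\bar t.$$
By Proposition \ref{prop_metric}, $\varphi$ is subharmonic on $\Delta$. By the same proposition and Lemma \ref{lem_bounded}, we have $\partial^2\varphi/\partial t\partial\bar t\geq c\,e^\varphi$ outside a set of measure zero, and hence as distributions. Here $c>0$ does not depend on $f$. The Ahlfors--Schwarz lemma \cite[Lemma 3.2]{dem} then gives
\begin{equation}\label{eq_ahlfors}
e^{\varphi(t)}\leq\frac2{c\,(1-|t|^2)^2}.
\end{equation}

Take $x\in X$ and $y\in\overline X$ with $y\neq x$. Choose a compact neighborhood $V\subset X$ of $x$, not containing $y$, on which $\tau$ is single valued and takes the value $\tau(x)$ only at $x$. The potential $\psi$ is bounded from below on $V$.

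A chain of discs from $x$ to $y$ yields a path, which we follow until it first reaches $\partial V$. The Siegel length of this part is at least the distance from $\tau(x)$ to $\tau(\partial V)$, which is positive. By \eqref{eq_ahlfors} it is at most a fixed multiple of the Poincar\'e length of the chain. So the pseudodistance from $x$ to $y$ is positive.
\end{proof}

\section{The moduli space of $\ell$th roots of large level}

The coarse space $\R_{g,\ell}^k$ is finite over $\M_g$, and it is Zariski open in $\overline\R_{g,\ell}^k$ (see \cite[\S2]{gal}). Nothing else about the compactification will be used.

\begin{proof}[Proof of Theorem A]
Let $\A_{g,1}^\circ(r)\subset\A_{g,1}(r)$ be the open set of triples $(A,h,P)$ such that $\langle P\rangle$ is not special. By Lemma \ref{lem_aut} these triples have no automorphisms. Therefore $\A_{g,1}^\circ(r)$ carries a universal marked family.

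Consider a component of $\R_{g,\ell}^k$ of level $r$. The map
$$[C,L]\mapsto[JC,\Theta,\eta]\in\A_{g,1}(r)$$
is quasi-finite by the Torelli theorem. Since $n_g=n(g,1)$, the preimage $X$ of $\A_{g,1}^\circ(r)$ is the complement of the $S$-locus. Thus $X$ carries a marked family with no special fiber, which has maximal variation on every subvariety.

Now (i) follows from Theorem \ref{teo_gt}, (ii) from Theorem \ref{teo_kob} and (iii) from Lemma \ref{lem_zero}. A proper closed subgroup of a simple abelian variety is finite, and its degree is its order. So (iv) follows from (iii) and Theorem \ref{teo_vol}. The same argument applies to $X=\A_{g,1}^\circ(r)$.
\end{proof}

\begin{coro}
Every component of $\overline\R_{g,\ell}^k$ of level larger than $\delta_g$ is of general type. All its subvarieties which are not of general type, and all its non-constant entire curves, lie in one proper closed subset.
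\end{coro}
\begin{proof}
The component dominates $\M_g$, and a very general Jacobian is simple.
\end{proof}

\begin{rmk}
Lang conjectured that rational points are never Zariski dense on a positive-dimensional variety of general type. Under this conjecture, Theorem A shows that $\R_{g,\ell}^k\setminus S_{g,\ell}^k$ has finitely many points over each number field.
\end{rmk}

\section{The $S$-locus}

We begin with an example. Fix an elliptic curve $E$, a line bundle $\alpha$ of order $\ell$ on $E$, and a line bundle $M$ of degree $g-1$. A reduced divisor in $|M^{\xx2}|\cong\mathbb P^{2g-3}$ defines a double cover $f\colon C\to E$ of genus $g$. As $f$ is ramified, $f^*\alpha$ has order $\ell$. The pairs $[C,f^*\alpha]$ fill a unirational subvariety of $\R_{g,\ell}^0$ of dimension $2g-3$. Along it, the torsion point stays in a constant abelian subvariety. We show that this behavior is general.

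\begin{defin}[core]
Consider a principally polarized $(A,h)$ over an algebraically closed field of characteristic $0$, and a finite subgroup $\Gamma$. If $\Gamma$ is special, let $G$ be the subgroup given by Lemma \ref{lem_zero}, and replace $(A,h,\Gamma)$ by $(G^0,h|_{G^0},\Gamma\cap G^0)$. We repeat this, each time with the current values of $g$ and $\chi$, until the abelian variety is zero or the subgroup is not special. The resulting abelian subvariety $B\subset A$ is the \emph{core} of $\Gamma$.
\end{defin}

\begin{lemma}\label{lem_core}
The core is canonically determined by $(A,h,\Gamma)$. Both $\deg B$ and $[\Gamma:\Gamma\cap B]$ are bounded by an effective constant $c_0(g)$.
\end{lemma}
\begin{proof}
There are at most $g$ steps. At each of them Lemma \ref{lem_zero} bounds $[G:G^0]$ and $\chi(G^0)$ in terms of the current values of $g$ and $\chi$.
\end{proof}

\begin{teo}\label{teo_core}
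Let $Z\subset\R_{g,\ell}^k$ be any irreducible subvariety of level larger than $c_0(g)$. Let $B\subset JC$ be the core of $\langle\eta\rangle$ at the geometric generic point of $Z$, and let $\nu\leq c_0(g)$ be the least positive integer with $\nu\eta\in B$. Then $B\neq0$, and the moduli of $(B,\Theta|_B,\nu\eta)$ define a dominant rational map $Z\dashrightarrow Z'$ to a variety of general type. If $F$ is a component of a very general fiber, then
$$\kappa(Z)=\dim Z'+\kappa(F).$$
\end{teo}
\begin{proof}
We have $\nu\eta\neq0$, so $B\neq0$. As the core is canonical, the moduli point of $(B,\Theta|_B,\nu\eta)$ is invariant under the Galois group of $\C(Z)$. This gives the rational map, and we let $Z'$ be the closure of its image.

The subgroup $\langle\nu\eta\rangle$ is not special in $B$, so the triple has no automorphisms by Lemma \ref{lem_aut}. Hence a dense open subset of $Z'$ carries a universal family, and $Z'$ is of general type by Theorem \ref{teo_gt}. The same is true for the base of the Stein factorization. The formula is the additivity of Kodaira dimension for fibrations over a base of general type, due to Kawamata and Viehweg (see \cite{vie}).
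\end{proof}

In particular, along a subvariety which is rationally connected or has Kodaira dimension $0$, the triple $(B,\Theta|_B,\nu\eta)$ is constant.

\begin{proof}[Proof of Theorem B]
We set $c(g)=c_0(8g)$ and $K=\C(Z)$. Let $\Gamma\subset A(K)$ be the given group. By Zarhin's trick \cite{zar}, the abelian variety $A'=(A\times A^\vee)^4$ has a principal polarization over $K$. We see $A$ as the first factor of $A'$.

Let $B\subset A'$ be the core of $\Gamma$. Being canonical, it is defined over $K$. By Lemma \ref{lem_core}, the image of $\Gamma$ in the quotient $A/(A\cap B)$ has at most $c(g)$ elements. So this quotient is zero, that is $A\subset B$. Then $A$ is an isogeny factor of $B$, and $B$ has maximal variation.

The group $\Gamma\cap B$ is not special in $B$. We spread out $(B,\Gamma\cap B)$ to a marked family over an open subset of $Z$, and we apply Theorem \ref{teo_gt}.
\end{proof}

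\begin{thebibliography}{99}

\bibitem{ava}
Dan Abramovich and Anthony V\'arilly-Alvarado.
\newblock Level structures on abelian varieties, Kodaira dimensions, and Lang's conjecture.
\newblock {\em Adv. Math.}, 329:523--540, 2018.

\bibitem{bt}
Benjamin Bakker and Jacob Tsimerman.
\newblock The geometric torsion conjecture for abelian varieties with real multiplication.
\newblock {\em J. Differential Geom.}, 109(3):379--409, 2018.

\bibitem{bl}
Christina Birkenhake and Herbert Lange.
\newblock {\em Complex abelian varieties}.
\newblock Springer, second edition, 2004.

\bibitem{bou}
S\'ebastien Boucksom.
\newblock On the volume of a line bundle.
\newblock {\em Internat. J. Math.}, 13(10):1043--1063, 2002.

\bibitem{brun}
Yohan Brunebarbe.
\newblock A strong hyperbolicity property of locally symmetric varieties.
\newblock {\em Ann. Sci. \'Ec. Norm. Sup\'er. (4)}, 53(6):1545--1560, 2020.

\bibitem{cad}
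Beno\^it Cadorel.
\newblock Subvarieties of quotients of bounded symmetric domains.
\newblock {\em Math. Ann.}, 384, 2022.

\bibitem{ct}
Anna Cadoret and Akio Tamagawa.
\newblock Uniform boundedness of $p$-primary torsion of abelian schemes.
\newblock {\em Invent. Math.}, 188(1):83--125, 2012.

\bibitem{cefs}
Alessandro Chiodo, David Eisenbud, Gavril Farkas, and Frank-Olaf Schreyer.
\newblock Syzygies of torsion bundles and the geometry of the level $\ell$ modular variety over $\overline{\M}_g$.
\newblock {\em Invent. Math.}, 194(1):73--118, 2013.

\bibitem{chiofar}
Alessandro Chiodo and Gavril Farkas.
\newblock Singularities of the moduli space of level curves.
\newblock {\em J. Eur. Math. Soc.}, 19(3):603--658, 2017.

\bibitem{dem}
Jean-Pierre Demailly.
\newblock Algebraic criteria for Kobayashi hyperbolic projective varieties and jet differentials.
\newblock In {\em Algebraic geometry, Santa Cruz 1995}, Proc. Sympos. Pure Math. 62, Part 2, pages 285--360, 1997.

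\bibitem{far26}
Gavril Farkas.
\newblock Non-abelian Brill--Noether divisors and the Kodaira dimension of $\overline{\M}_{19}$ and $\overline{\M}_{20}$.
\newblock arXiv:2612.45211.

\bibitem{farlud}
Gavril Farkas and Katharina Ludwig.
\newblock The Kodaira dimension of the moduli space of Prym varieties.
\newblock {\em J. Eur. Math. Soc.}, 12(3):755--795, 2010.

\bibitem{gal}
Mattia Galeotti.
\newblock Singularities of moduli of curves with a universal root.
\newblock arXiv:1504.00568.

\bibitem{hs}
Marc Hindry and Joseph H. Silverman.
\newblock The canonical height and integral points on elliptic curves.
\newblock {\em Invent. Math.}, 93(2):419--450, 1988.

\bibitem{igusa}
Jun-ichi Igusa.
\newblock {\em Theta functions}.
\newblock Springer, 1972.

\bibitem{jsx}
Zhuchao Ji, Jiarui Song, and Junyi Xie.
\newblock A geometric approach to the uniform boundedness of $\ell$-primary torsion points.
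\newblock arXiv:2601.15089.

\bibitem{loo}
Nicole Looper.
\newblock Arakelov--Green's functions for dynamical systems on projective varieties.
\newblock Preprint, 2024.

\bibitem{ly}
Nicole Looper and Jit Wu Yap.
\newblock Uniform boundedness of torsion points on abelian varieties over function fields.
\newblock Preprint, 2026.

\bibitem{mem}
Soheil Memariansorkhabi.
\newblock Sparsity of rational points on torsion level covers of Hilbert modular varieties.
\newblock arXiv:2609.30033.

\bibitem{nadel}
Alan M. Nadel.
\newblock The nonexistence of certain level structures on abelian varieties over complex function fields.
\newblock {\em Ann. of Math. (2)}, 129(1):161--178, 1989.

\bibitem{phil}
Patrice Philippon.
\newblock Lemmes de z\'eros dans les groupes alg\'ebriques commutatifs.
\newblock {\em Bull. Soc. Math. France}, 114(3):355--383, 1986.

\bibitem{schmid}
Wilfried Schmid.
\newblock Variation of Hodge structure: the singularities of the period mapping.
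\newblock {\em Invent. Math.}, 22:211--319, 1973.

\bibitem{vie}
Eckart Viehweg.
\newblock Weak positivity and the additivity of the Kodaira dimension for certain fibre spaces.
\newblock In {\em Algebraic varieties and analytic varieties}, Adv. Stud. Pure Math. 1, pages 329--353, 1983.

\bibitem{zar}
Yuri G. Zarhin.
\newblock A finiteness theorem for unpolarized abelian varieties over number fields with prescribed places of bad reduction.
\newblock {\em Invent. Math.}, 79(2):309--321, 1985.

\end{thebibliography}

\end{document}
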